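\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,esint}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ls}{\mathcal{L}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\vf}{\mathfrak{v}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}

\title[Magnetic Schr\"odinger operators on Lie groups]{Magnetic Schr\"odinger operators on Lie groups:\\ an effective potential and a characterization of discrete spectrum}
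\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To an arbitrary magnetic potential $A$ on a sub-Riemannian Lie group we attach an explicit gauge invariant function $W_A$, built from the fluxes through triangles. We prove that, for every electric potential $V\geq 1$, the $k$-th eigenvalue of the magnetic Schr\"odinger operator is comparable to that of the non-magnetic operator $\Ls+V+W_A$, uniformly in $A$, $V$ and $k$. We also characterize all magnetic Hardy weights in terms of $W_A$. On $\R^n$, this gives a necessary and sufficient condition for a magnetic field to produce a purely discrete spectrum, stated in terms of the field alone and free of regularity assumptions.
\end{abstract}

\maketitle

\section{Introduction}

We study the spectrum of magnetic Schr\"odinger operators on Lie groups. These are the operators
\[
H_{A,V}=\nabla_A^*\nabla_A+V,\qquad \nabla_A=\nabla+iA,
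\]
where $\nabla$ is the horizontal gradient of a left-invariant sub-Riemannian structure, $A$ is a real horizontal vector field in $L^2_\loc$, and $V\in L^1_\loc$ is bounded from below. On $\R^n$, when $A=0$, the capacitary criterion of Mol\v{c}anov~\cite{Mol}, sharpened by Maz'ya and Shubin~\cite{MS}, tells exactly when the spectrum is purely discrete. Avron, Herbst and Simon~\cite{AHS} showed that a magnetic field can have this effect by itself, and the problem of recognizing such ``magnetic bottles'' goes back to their work. The size of the field does not decide the matter, as Dufresnoy~\cite{Duf} and Iwatsuka~\cite{Iw} found operators with essential spectrum for which $|\dd A|\to\infty$.

The Euclidean results obtained since then are of two kinds. Explicit criteria and eigenvalue bounds are known for regular fields: polynomial ones~\cite{MN}, fields with controlled derivatives~\cite{Iw,HM}, fields in a reverse H\"older class with a gradient bound~\cite{Shen1,Shen2}, and fields with a preferred direction~\cite{Poggi}; see~\cite{LPR} for systems. The criteria which apply to all fields are instead implicit. Those of~\cite{KS,KMS1} involve the lowest eigenvalue of the magnetic Laplacian on cubes. The one of Kondratiev, Maz'ya and Shubin~\cite{KMS2}, which is the closest to ours, applies Mol\v{c}anov's functional to $V+|A+\nabla\theta|^2$ after a minimization over all gauges $e^{i\theta}$ defined off a negligible set. On general Lie groups, Bruno and Calzi~\cite{BC} developed a theory of discrete spectrum for $A=0$. Magnetic Hardy inequalities on the Heisenberg group appear in~\cite{CFKP}.

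We show that every magnetic field is spectrally equivalent to an electric potential given by a formula. On $\R^n$ the formula is
\begin{equation}\label{Weucl}
\Wc_A(x)=\int_{\R^n}\!\int_{\R^n}\frac{\sin^2\big(\frac12\Phi(x,y,z)\big)}{(|x-y|+|x-z|)^{2n+2}}\,\dd y\,\dd z,
\end{equation}
where $\Phi(x,y,z)$ is the magnetic flux through the triangle with vertices $x,y,z$. On a connected Lie group we define an analogous function $W_A$ by means of small triangles with horizontal sides. Let $Q_{A,V}$ be the form of $H_{A,V}$, let $\lambda_k(A,V)$ be its min-max values, and shift $V$ so that $V\geq1$. Our main results, whose constants do not depend on $A$, $V$ or $k$, are:
\begin{itemize}
\item the Hardy inequality $\int W_A|u|^2\leq CQ_{A,1}(u)$ (Theorem~\ref{teo:Hardy});
\item a reverse diamagnetic inequality: there are functions $\chi_m$ with $\sum_m|\chi_m|^2=1$ and $\sum_m Q_{A,1}(v\chi_m)\leq CQ_{0,1+W_A}(v)$ for all $v$ (Theorem~\ref{teo:reverse});
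\item the two-sided estimate
\[
C^{-1}\lambda_k(0,V+W_A)\leq\lambda_k(A,V)\leq C\lambda_k(0,V+W_A)
\]
for all $k\geq 1$ (Theorem~\ref{teo:main}).
\end{itemize}
They reduce several magnetic problems to non-magnetic ones.
\begin{itemize}
\item The spectrum of $H_{A,V}$ is purely discrete if and only if that of $H_{0,V+W_A}$ is. Thus the criteria of~\cite{BC} extend to arbitrary magnetic fields (Corollary~\ref{cor:discrete}).
\item On $\R^n$, the spectrum is purely discrete if and only if $V+\Wc_A$ satisfies Mol\v{c}anov's condition (Theorem~\ref{teo:eucl}).
\item Up to constants, the Hardy weights of the magnetic form are exactly those of the non-magnetic form with potential $W_A$ (Corollary~\ref{cor:weights} and Theorem~\ref{teo:eucl}). The first inequalities of this type are due to Laptev and Weidl~\cite{LW}.
\end{itemize}
As far as we know, these results are new already in the plane and for smooth fields. We do not attempt to compute the constants.

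Several ingredients of the proofs have precedents. Fluxes through triangles are used in the trace theory of magnetic Sobolev spaces~\cite{NVS}. Control of a gradient by second order quantities at all scales is as in Dorronsoro's theorem~\cite{Dor}. Lemma~\ref{lem:decay} follows the method of Christ~\cite{Christ} and Ricci and Stein~\cite{RS}, Lemma~\ref{lem:cubic} is in the spirit of~\cite{Ng}, and Bessel's inequality is used in Lemma~\ref{lem:disjoint} as in~\cite{Rumin}. The functions $\chi_m$ embed a line bundle in a trivial Hilbert bundle, as in the theory of universal connections~\cite{NR}.

\smallskip

Section~\ref{Sec:prel} introduces the setting and the potential $W_A$. The Hardy inequality is proved in Section~\ref{Sec:Hardy} and its converse in Section~\ref{Sec:reverse}. In Section~\ref{Sec:spectrum} we draw the spectral consequences and discuss the Euclidean case.

\section{Lie groups and magnetic Schr\"odinger operators}\label{Sec:prel}

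\subsection{Preliminaries on Lie groups}

Let $G$ be a connected Lie group with identity $e$, Lie algebra $\gf$, left Haar measure $\mu$ and modular function $\delta_G$, so that $\rho=\delta_G^{-1}\mu$ is a right Haar measure. Let $\Hc$ be a subspace which generates $\gf$, with a scalar product and an orthonormal basis $X_1,\dots,X_\nu$, and put $\nabla u=\sum_j(X_ju)X_j$. Balls refer to the Carnot--Carath\'eodory distance $d$, and $B_r=B(e,r)$. Averages over balls are taken with respect to $\mu$, and averages over subsets of $\Hc$ with respect to the Lebesgue measure. We write $\|\cdot\|$ for the norm of $L^2(\rho)$, on which the translations $R_yu(x)=u(xy)$ are unitary.

Constants, and the meaning of ``$r$ is small'', never depend on the potentials $A$ and $V$.

Write $\gf=\vf_1\oplus\dots\oplus\vf_s$, where $\vf_1=\Hc$ and $\vf_1\oplus\dots\oplus\vf_k$ is spanned by the brackets of at most $k$ elements of $\Hc$. Let $D_r$ act as $r^k$ on $\vf_k$. By the Baker--Campbell--Hausdorff formula, on any bounded set the product
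\[
Y*_rZ=D_r^{-1}\log(\exp D_rY\,\exp D_rZ)
\]
is analytic in $(r,Y,Z)$ for small $r$, up to and including $r=0$. The limit $*_0$ is the law of a stratified group generated by $\Hc$. Hence, in the coordinates $y=\exp D_rY$, the vector fields $rX_j$ and the density of $r^{-d_0}\mu$ are smooth up to $r=0$, where $d_0=\sum_kk\dim\vf_k$. In these coordinates $B_r$ lies between two fixed bounded neighbourhoods of $0$, and $\mu(B_r)\asymp r^{d_0}$; see~\cite{NSW}. Define
\[
F_r\colon\Hc^N\to\gf,\qquad F_r(\zeta)=\zeta_1*_r\dots*_r\zeta_N.
\]
We fix $N$ such that $F_0$ is a submersion at some point of $F_0^{-1}(0)$. This is possible by the usual proof of Chow's theorem~\cite[Chapter 3]{ABB}.

For $y$ near $e$, let $\ell(y)\in\Hc$ be the $\vf_1$-component of $\log y$. Take a probability measure on $\gf$ with an even, smooth density of small support, and let $\phi_r\mu$ be its image under $\exp D_r$. Then $\phi_r$ is supported in $B_r$, the measure $\phi_r\mu$ is invariant under inversion, $\int\ell\phi_r\,\dd\mu=0$, and
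\begin{equation}\label{phider}
|\nabla_z^k\phi_r(z^{-1}y)|\leq Cr^{-k}\mu(B_r)^{-1},\qquad k=0,1,2.
\end{equation}
The operator $P_r=\int\phi_r(y)R_y\,\dd\mu(y)$ is symmetric on $L^2(\rho)$. Since $f^2\leq2(f-P_rf)^2+2P_r(f^2)$, for real $f$ and $0\leq h\leq4$ we have
\begin{equation}\label{transfer}
\int_G hf^2\,\dd\rho\leq8\|f-P_rf\|^2+2\int_G(P_rh)f^2\,\dd\rho.
\end{equation}

Let $\Fc_r$ be the set of real functions $\varphi$ which vanish off $B_{2r}$ and satisfy
\[
|\varphi|\leq\mu(B_{2r})^{-1},\qquad\int\varphi\,\dd\mu=0,\qquad\Big|\int\ell\varphi\,\dd\mu\Big|\leq r^2.
\]

\begin{lemma}\label{lem:flat}
There is $C_0>0$ with the following property. Let $r$ be small and $K\geq2$. Let $\sigma$ be a real measure on $B_{2r/K}$ of total variation at most $4$, with $\sigma(G)=0$ and $|\int\ell\,\dd\sigma|\leq(r/K)^2$. Then $\sigma*\phi_r=\int\phi_r(z^{-1}\,\cdot\,)\,\dd\sigma(z)$ belongs to $C_0K^{-2}\Fc_r$.
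\end{lemma}

\begin{proof}
If $v$ is smooth, then $v-v(e)-\langle\nabla v(e),\ell\rangle$ and its horizontal gradient vanish at $e$. Integrating twice along horizontal curves, we get
\[
\Big|\int v\,\dd\sigma\Big|\leq C(r/K)^2\sup_{B_{2r/K}}\big(|\nabla v|+|\nabla^2v|\big).
\]
The choice $v(z)=\phi_r(z^{-1}y)$ and~\eqref{phider} give the bound on $|\sigma*\phi_r|$. The choice $v=P_r\ell$, whose derivatives are bounded near $e$ uniformly in $r$, gives the bound on $\int\ell\,(\sigma*\phi_r)\,\dd\mu$. The conditions on the support and on the integral are clear.
\end{proof}

\subsection{Magnetic Schr\"odinger operators}

Let $A\in L^2_\loc(G;\Hc)$ and $V\in L^1_\loc$, with $V\geq1$. The operator $H_{A,V}$ is the self-adjoint operator on $L^2(\mu)$ defined by the closure of
\[
Q_{A,V}(u)=\int_G\big(|\nabla_Au|^2+V|u|^2\big)\,\dd\mu,\qquad u\in C_c^\infty.
\]
Thus $H_{0,V}$ is the operator $\Ls+V$ of~\cite{BC}. Let $\Dc$ be the space of bounded, compactly supported $u$ with $\nabla u\in L^2$. By mollification, $\Dc$ is contained in the form domain. We shall use the diamagnetic inequality $|\nabla|u||\leq|\nabla_Au|$.

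The min-max values $\lambda_k(A,V)$, $k\geq1$, are the eigenvalues below the essential spectrum, followed if necessary by its infimum. The spectrum is purely discrete if and only if $\lambda_k(A,V)\to\infty$.

The map $u\mapsto\delta_G^{1/2}u$ is unitary from $L^2(\mu)$ onto $L^2(\rho)$, and $|\nabla\delta_G|\leq C\delta_G$. Since $V\geq1$, this map changes the form by a bounded factor. \emph{In the proofs we therefore replace $\mu$ with $\rho$ in $Q_{A,V}$.}

\subsection{The effective potential}

A \emph{polygon} is a finite, possibly empty, sequence $\gamma=(\xi_1,\dots,\xi_n)$ of elements of $\Hc$, called its sides. We identify it with the horizontal curve made of the arcs $y_{k-1}\exp t\xi_k$, $t\in[0,1]$, where $y_k=\exp\xi_1\cdots\exp\xi_k$ and $y_0=e$. Its length is $|\gamma|=\sum_k|\xi_k|$, and it is closed if $y_n=e$. We write $\gamma\gamma'$ for concatenation and $\bar\gamma=(-\xi_n,\dots,-\xi_1)$. For $b\in L^2_\loc(G;\Hc)$, put
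\[
I_\gamma b(x)=\sum_k\int_0^1\langle b(xy_{k-1}\exp t\xi_k),\xi_k\rangle\,\dd t,\qquad\tau_\gamma=e^{iI_\gamma A}R_{y_n}.
\]
By Fubini's theorem these integrals converge for almost every $x$, and pointwise statements are meant in this sense.

The parallel transports $\tau_\gamma$ are unitary on $L^2(\rho)$, with $\tau_{\gamma\gamma'}=\tau_\gamma\tau_{\gamma'}$ and $\tau_{\bar\gamma}=\tau_\gamma^{-1}$. For $\xi\in\Hc$, the map $t\mapsto\tau_{t\xi}$ is a unitary group whose generator acts as $u\mapsto\langle\nabla_Au,\xi\rangle$. In particular,
\begin{equation}\label{lip}
\|\tau_\gamma u-u\|\leq|\gamma|\,\|\nabla_Au\|,\qquad u\in C_c^\infty.
\end{equation}

A random polygon is \emph{admissible at scale $r$}, with constant $M\geq1$, if it has a fixed number $n\leq M$ of sides, its length is at most $Mr$, and the law of each side has density at most $Mr^{-\nu}$. The sides need not be independent. Admissibility is preserved by reversal and concatenation, with a change of constant.

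\begin{definition}
A \emph{path system} consists of a number $R\in(0,1]$, a standard probability space $\Omega$, and a measurable family of polygons $\gamma_r(y,\omega)$ joining $e$ to $y$, for $r\in(0,R]$, $y\in B_{2r}$ and $\omega\in\Omega$. We require $\gamma_r(y,\omega)$ to be admissible at scale $r$, with a constant independent of $r$, when $y$ is uniformly distributed in $B_{2r}$ and independent of $\omega$.
\end{definition}

Admissibility then holds whenever $y\in B_{2r}$ is independent of $\omega$ and has density at most $C/\mu(B_r)$. On $\R^n$, the segments from $0$ to $y$ form a path system.

\begin{lemma}
Path systems exist.
\end{lemma}

\begin{proof}
Apply the inverse function theorem, with parameter $r$, at a point where $F_0$ vanishes and is a submersion. We obtain a neighbourhood $O$ of $0$ in $\gf$, a Euclidean ball $\Omega$ and, for small $r$, diffeomorphisms $\Xi_r$ of $O\times\Omega$ into a fixed bounded subset of $\Hc^N$. Their Jacobians are bounded from below, and $F_r(\Xi_r(Y,\omega))=Y$. Choose $a$ such that $B_{2r}\subseteq\exp D_{ar}O$ for small $r$, and define
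\[
\gamma_r(\exp D_{ar}Y,\omega)=ar\,\Xi_{ar}(Y,\omega).
\]
If $y$ and $\omega$ are uniform and independent, then $(Y,\omega)$ has a bounded density. Hence so do $\Xi_{ar}(Y,\omega)$ and its $N$ components.
\end{proof}

From now on a path system is fixed, and constants may depend on it.

\begin{definition}
Let $y$ be uniform in $B_r$, let $\xi$ be uniform in $\{|\xi|\leq r\}\subset\Hc$, and let $y,\xi,\omega$ be independent. Consider the closed random polygon, or \emph{triangle},
\[
T_r=\gamma_r(y,\omega)\;(\xi)\;\overline{\gamma_r(y\exp\xi,\omega)}.
\]
The \emph{effective potential} of $A$ is
\[
W_A(x)=\int_0^Rw_r(x)\,\frac{\dd r}{r^3},\qquad w_r(x)=\E\,\big|1-e^{iI_{T_r}A(x)}\big|^2.
\]
\end{definition}

The triangle $T_r$ is admissible at scale $r$. Since it is closed, $W_A$ is gauge invariant.

\section{A Hardy inequality}\label{Sec:Hardy}

In this section we bound $W_A$ by the magnetic form. We need two linear lemmas and a nonlinear one. Let $\Delta$ be the operator on $L^2(\rho)$ associated with the form $\|\nabla b\|^2$, and put $M_\xi=\int_0^1R_{\exp t\xi}\,\dd t$ for $\xi\in\Hc$.

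\begin{lemma}\label{lem:decay}
There is $\kappa>0$ such that, if $r$ is small, $\Lambda\geq1/r$, and $b$ lies in the spectral subspace of $\Delta$ for $[\Lambda^2,\infty)$, then
\[
\fint_{|\xi|\leq r}\|M_\xi b\|^2\,\dd\xi\leq C(r\Lambda)^{-\kappa}\|b\|^2.
\]
\end{lemma}

\begin{proof}
The left hand side is $\langle Tb,b\rangle$, where
\[
T=\int_\Hc p(\zeta)R_{\exp r\zeta}\,\dd\zeta,\qquad p(\zeta)=c\int_{\min(|\zeta|,1)}^1(1-t)t^{-\nu}\,\dd t.
\]
The function $p$ is $C^1$ off the origin and belongs to $L^q$ for some $q>1$. Since $T\geq0$, Jensen's inequality gives $\langle Tb,b\rangle\leq\|T^Nb\|^{1/N}\|b\|^{2-1/N}$. It is thus enough to bound $\|T^Nb\|$ by a negative power of $r\Lambda$. We have
\[
T^N=\int_{\Hc^N}p^{\otimes N}(\zeta)\,R_{\exp D_rF_r(\zeta)}\,\dd\zeta.
\]

Let $J_r$ be a maximal minor of the differential of $F_r$ with $J_0\not\equiv0$, and put $\tilde J_r=J_r\prod_k|\zeta_k|^2$. As $\tilde J_0$ is a non-constant polynomial, one of its iterated directional derivatives is a non-zero constant. For small $r$, the same derivative of $\tilde J_r$ stays away from $0$ on a cube containing the support of $p^{\otimes N}$. By the one-dimensional sublevel set estimate, the set $\{|\tilde J_r|\leq2\eta\}$ has measure at most $C\eta^c$ in that cube, for $\eta\in(0,1]$.

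Take a smooth $\chi$ equal to $0$ on $[-1,1]$ and to $1$ off $[-2,2]$. Let $T'$ be obtained by inserting the factor $\chi(\tilde J_r/\eta)$ in the last integral. By H\"older's inequality, $\|T^N-T'\|\leq C\eta^{c'}$. The density of $T'$ is compactly supported, with $C^1$ norm at most $C\eta^{-C}$, and $|J_r|\geq c\eta$ on its support. On this support, by Cramer's rule, $rX_j$ lifts through $\exp D_rF_r$ to a vector field in $\zeta$ of $C^1$ norm at most $C\eta^{-C}$. An integration by parts then gives
\[
\|T'X_jh\|\leq C\eta^{-C}r^{-1}\|h\|,\qquad h\in C_c^\infty.
\]
By duality $\|\Delta^{1/2}T'^*\|\leq C\eta^{-C}r^{-1}$, so that
\[
\|T^Nb\|\leq C\big(\eta^{c'}+\eta^{-C}(r\Lambda)^{-1}\big)\|b\|.
\]
We conclude by taking for $\eta$ a small negative power of $r\Lambda$.
\end{proof}

Let $\Delta$ act on vector fields componentwise, and define
\[
\Theta_r(b)^2=\|\vartheta(r^2\Delta)b\|^2+r^2\|b\|^2,\qquad\vartheta(s)=\min(s^{1/2},s^{-\kappa/4}).
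\]
By the spectral theorem, if $0<r_{j+1}\leq r_j/2$ and $r_0\leq1$, then
\begin{equation}\label{square}
\int_0^1\Theta_r(b)^2\,\frac{\dd r}{r}+\sum_j\Theta_{r_j}(b)^2\leq C\|b\|^2.
\end{equation}

\begin{lemma}\label{lem:linear}
Let $r$ be small. If $\gamma$ is closed and admissible at scale $r$, then
\[
\E\|I_\gamma b\|^2\leq Cr^2\Theta_r(b)^2,\qquad b\in L^2(G;\Hc).
\]
Moreover, $\|f-P_rf\|\leq Cr\,\Theta_r(\nabla f)$ for every real $f\in\Dc$.
\end{lemma}

\begin{proof}
Let $\gamma$ be any admissible polygon, and write $b=b'+b''$ with $b'=\mathbf 1_{[0,r^{-2})}(\Delta)b$. Note that $I_\gamma b=\sum_kR_{y_{k-1}}\langle M_{\xi_k}b,\xi_k\rangle$. Apply Lemma~\ref{lem:decay}, at scale $Mr$, to the pieces of $b''$ on which $r\sqrt\Delta\in[2^m,2^{m+1})$, and sum over $m\geq0$ by the Cauchy--Schwarz inequality. This gives $\E\|I_\gamma b''\|^2\leq Cr^2\Theta_r(b)^2$.

Next, $\|R_yb'-b'\|\leq Cr\|\nabla b'\|\leq C\Theta_r(b)$ for every point $y$ of $\gamma$. Therefore, with $\Sigma=\sum_k\xi_k$,
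\[
\E\,\|I_\gamma b-\langle b',\Sigma\rangle\|^2\leq Cr^2\Theta_r(b)^2.
\]
By the Baker--Campbell--Hausdorff formula, $|\Sigma-\ell(y_n)|\leq Cr^2$. If $\gamma$ is closed, then $\ell(y_n)=0$ and the first claim follows. For the second, take $\gamma=\gamma_r(y,\omega)$ where $y$ has density $\phi_r$. Then $P_rf-f=\E\,I_\gamma\nabla f$ and $|\E\Sigma|\leq Cr^2$.
\end{proof}

Given functions $f,g\geq0$, define
\[
\Gamma_r=r^{-2}f^2\min\big(rg/f,\,(rg/f)^3\big),
\]
with $\Gamma_r=0$ where $f=0$. For $r_j$ as in~\eqref{square}, we have pointwise
\begin{equation}\label{Gammasum}
\int_0^\infty\Gamma_r\,\frac{\dd r}{r}+\sum_j\Gamma_{r_j}\leq Cg^2.
\end{equation}

\begin{lemma}\label{lem:cubic}
Let $l\leq Mr$, and let $f\geq0$ be absolutely continuous on $[0,l]$ with $|f'|\leq g$. If $m=f(0)>0$ and $J=\int_0^lg$, then
\[
m^2\min(1,J/m)^3\leq C_M\,r\int_0^l\Gamma_r.
\]
\end{lemma}

\begin{proof}
Let $[0,l']$ be the largest initial interval on which $m/2\leq f\leq2m$. Then $J'=\int_0^{l'}g\geq\min(J,m/2)$. Let $\beta(t)=t^3$ for $t\leq1$ and $\beta(t)=3t-2$ for $t\geq1$. This function is convex and comparable to $\min(t,t^3)$, so that $r^2\Gamma_r\geq cm^2\beta(rg/m)$ on $[0,l']$. Jensen's inequality on $[0,Mr]$, applied to $\mathbf 1_{[0,l']}\,rg/m$, gives $r\int_0^{l'}\Gamma_r\geq cm^2\beta(J'/(Mm))$.
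\end{proof}

\begin{theorem}\label{teo:Hardy}
There is $C>0$ such that, for all $A\in L^2_\loc(G;\Hc)$ and $u\in\Dc$,
\[
\int_GW_A|u|^2\,\dd\mu\leq CQ_{A,1}(u).
\]
In particular, $W_A\in L^1_\loc$.
\end{theorem}

\begin{proof}
By density and Fatou's lemma, we may assume that $u\in C_c^\infty$. Put $f=|u|$ and $g=|\nabla_Au|$. Let $b=\operatorname{Im}(\bar u\nabla_Au)/f$ where $u\neq0$, and $b=0$ elsewhere. Then $|b|\leq g$ and $|\nabla f|\leq g$. Where $u\neq0$, we have locally $b/f=A+\nabla\arg u$.

Let $\gamma$ be a closed polygon of length at most $Mr$. Suppose that $m=f(x)>0$, and let $J$ be the integral of $g$ along $x\gamma$ with respect to arc length. We claim that
\begin{equation}\label{pointwise}
m^2\big|1-e^{iI_\gamma A(x)}\big|^2\leq2|I_\gamma b(x)|^2+Cm^2\min(1,J/m)^3.
\end{equation}
This is obvious if $J\geq m/2$. If $J<m/2$, then $|f-m|\leq J$ and $f\geq m/2$ on $x\gamma$. Hence $e^{iI_\gamma A(x)}=e^{iI_\gamma(b/f)(x)}$ and
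\[
|m\,I_\gamma(b/f)(x)-I_\gamma b(x)|\leq2J^2/m,
\]
which proves~\eqref{pointwise}.

Take $\gamma=T_r$, bound the last term of~\eqref{pointwise} by Lemma~\ref{lem:cubic}, and integrate in $x$. By the right invariance of $\rho$ and Lemma~\ref{lem:linear}, for small $r$,
\[
\int_Gw_rf^2\,\dd\rho\leq Cr^2\Big(\Theta_r(b)^2+\int_G\Gamma_r\,\dd\rho\Big).
\]
By~\eqref{square} and~\eqref{Gammasum}, the small scales contribute at most $C\|g\|^2$ to $\int W_Af^2\,\dd\rho$. The remaining ones contribute at most $C\|f\|^2$, because $w_r\leq4$.
\end{proof}

\section{A reverse diamagnetic inequality}\label{Sec:reverse}

We now show that $W_A$ accounts for all the magnetic energy. To this end we construct a function $\psi$ of modulus $1$, with values in a Hilbert space, whose covariant gradient is controlled by $W_A$. It is obtained by averaging along parallel transports at finer and finer scales, with a renormalization after each step.

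For $\varphi$ supported in $B_{2r}$, define
\[
\tau_r[\varphi]=\int\varphi(y)\,\E_\omega\tau_{\gamma_r(y,\omega)}\,\dd\mu(y),\qquad S_r=\tau_r[\phi_r].
\]
These operators act also on Hilbert space valued functions.

The parameters are chosen in the following order. First comes a large number $K\geq2$. It is subject to~\eqref{K1} below and to $K\geq2C_0$, two conditions which involve only $G$ and $\Hc$. The random polygons to be considered at a scale $r$ are concatenations of boundedly many random segments and polygons of the path system, at scales between $r/K$ and $2r$. They are therefore admissible at scale $r$ with a single constant $M$, which depends on $K$; in this section, ``admissible'' refers to this constant. Finally, we put $L=M+2$, take $r_0\leq R/(2L)$ small, and set $r_j=K^{-j}r_0$.

We abbreviate $P_{r_j}$, $S_{r_j}$, $\phi_{r_j}$, $\tau_{r_j}[\,\cdot\,]$, $\Fc_{r_j}$ as $P_j$, $S_j$, $\phi_j$, $\tau_j[\,\cdot\,]$, $\Fc_j$. Define
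\begin{equation}\label{eps}
\eps_j(x)^2=r_j^2\int_{Lr_j}^{2Lr_j}w_s(x)\,\frac{\dd s}{s^3},\qquad\text{so that}\quad\eps_j\leq1,\quad\sum_jr_j^{-2}\eps_j^2\leq W_A.
\end{equation}

\subsection{Local gauges}

\begin{lemma}\label{lem:gauge}
For every $j$ and almost every $x$, there is a function $g=g_{x,j}$ of modulus $1$ such that, for every $\gamma$ admissible at scale $r_j$,
\begin{equation}\label{gauge1}
\E\fint_{B(x,2r_j)}|\tau_\gamma g-g|^2\leq C\eps_j(x)^2.
\end{equation}
Moreover, there is a number $c$ of modulus $1$ such that
\begin{equation}\label{gauge2}
\fint_{B(x,2r_{j+1})}|g_{x,j}-c\,g_{x,j+1}|^2\leq C\big(\eps_j(x)^2+\eps_{j+1}(x)^2\big).
\end{equation}
\end{lemma}

\begin{proof}
For $s\in[Lr_j,2Lr_j]$ and $\omega\in\Omega$, put $g(xy)=\exp(-iI_{\gamma_s(y,\omega)}A(x))$ for $y\in B_{2s}$, and $g=1$ elsewhere. By the definition of $w_s$, the quantity
\[
\fint_{B(x,s)}\fint_{|\xi|\leq s}|\tau_\xi g-g|^2
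\]
has mean $w_s(x)$ with respect to $\omega$. Hence we can choose $s$ and $\omega$ so that it is at most $C\eps_j(x)^2$. Now
\[
|\tau_\gamma g-g|(z)\leq\sum_k|\tau_{\xi_k}g-g|(zy_{k-1}),
\]
and $zy_{k-1}\in B(x,s)$ when $z\in B(x,2r_j)$. Integrating first in $z$, and then using the bound on the density of $\xi_k$, we get~\eqref{gauge1}.

Let $h=g_{x,j}\overline{g_{x,j+1}}$ and $\gamma=\gamma_{2r_{j+1}}(y,\omega)$, with $y$ uniform in $B_{4r_{j+1}}$. Then
\[
|h(zy)-h(z)|\leq|\tau_\gamma g_{x,j}-g_{x,j}|(z)+|\tau_\gamma g_{x,j+1}-g_{x,j+1}|(z).
\]
Apply~\eqref{gauge1} at both scales. Since $B(z,4r_{j+1})\supseteq B(x,2r_{j+1})$ for $z\in B(x,2r_{j+1})$, we obtain~\eqref{gauge2} with $c=h(z)$ for a suitable such $z$.
\end{proof}

\subsection{Almost parallel sections}

Let $\hf=\bigoplus_{j\geq0}\hf_j$, where $\hf_0=\mathbb C$ and $\hf_j=L^2(G\times\Omega)$ for $j\geq1$, with the measure $\mu$ on $G$. We write $|\cdot|$ for its norm.

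\begin{lemma}\label{lem:sections}
There are measurable functions $\psi_j\colon G\to\hf$, $j\geq0$, with $|\psi_j|=1$, such that the functions $t_j=1-|S_j\psi_j|^2$ satisfy
\[
|\psi_{j+1}-S_j\psi_j|\leq2t_j,\qquad\sum_jr_j^{-2}P_j(t_j^2)\leq C(1+W_A).
\]
\end{lemma}

\begin{proof}
Step 1: construction. For orthogonal vectors $a,\eta$ with $|a|\leq1$ and $|\eta|=1$, put
\[
\Nc(a,\eta)=\frac{a+(1-|a|)\eta}{|a+(1-|a|)\eta|}.
\]
The denominator lies between $\max(|a|,1/\sqrt2)$ and $1$. Therefore $|\Nc(a,\eta)-a|\leq2(1-|a|)$ and
\begin{equation}\label{Nlip}
|\Nc(a,\eta)-\Nc(a',\eta')|\leq C|a-a'|+C(1-|a|)|\eta-\eta'|.
\end{equation}
Also, $\Nc(ca,c\eta)=c\Nc(a,\eta)$ if $|c|=1$.

Let $h_j(p,z)=c_j(r_j-d(p,z))_+$, normalized by $\int h_j(p,z)^2\,\dd\mu(p)=1$. Define unit vectors $\eta_j(z)\in\hf_{j+1}$ by
\[
\eta_j(z)(p,\omega)=h_j(p,z)\exp\big(-iI_{\gamma_{r_j}(p^{-1}z,\omega)}A(p)\big).
\]
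We set $\psi_0=1\in\hf_0$ and $\psi_{j+1}=\Nc(S_j\psi_j,\eta_j)$. Then $\psi_j$ takes values in $\hf_0\oplus\dots\oplus\hf_j$, and the first inequality holds.

Step 2: decay of the oscillation. Fix $x$ as in Lemma~\ref{lem:gauge}, write $\eps_j=\eps_j(x)$, and put
\[
O_j=\inf_{v\in\hf}\Big(\fint_{B(x,2r_j)}|\psi_j-g_{x,j}v|^2\Big)^{1/2}\leq1.
\]
With $g=g_{x,j}$, consider the functions
\[
\Psi=P_j(\bar g\psi_j),\qquad Z(z)(p,\omega)=h_j(p,z)\bar g(p).
\]
If $\gamma=\gamma_{r_j}(y,\omega)$ and $y$ has density $\phi_j$, then $|S_j\psi_j-g\Psi|\leq\E|\tau_\gamma g-g|$. Likewise,
\[
|(\eta_j-gZ)(z)(p,\omega)|=h_j(p,z)\,|\tau_{\gamma_{r_j}(p^{-1}z,\omega)}g-g|(p).
\]
Thus~\eqref{gauge1} gives
\begin{equation}\label{models}
\fint_{B(x,r_j)}\big(|S_j\psi_j-g\Psi|^2+|\eta_j-gZ|^2\big)\leq C\eps_j^2.
\end{equation}

Since $|\bar g\psi_j|=1$, the quantity $1-|\Psi|^2$ is a variance, and it is at most $P_j|\bar g\psi_j-v|^2$ for every $v\in\hf$. Together with~\eqref{phider}, this shows that, for $z\in B(x,r_j)$,
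\begin{equation}\label{smooth}
\begin{gathered}
1-|\Psi(z)|^2\leq CO_j^2,\qquad|\Psi(z)-\Psi(x)|\leq CO_j\,d(x,z)/r_j,\\
|Z(z)-Z(x)|\leq C\,d(x,z)/r_j.
\end{gathered}
\end{equation}
The constants in~\eqref{smooth} depend only on $G$ and $\Hc$. By~\eqref{Nlip}, on $B(x,2r_{j+1})$ the function $\Nc(\Psi,Z)$ differs from its value at $x$ by at most $C_1K^{-1}O_j$, where $C_1\geq1$ depends only on $G$ and $\Hc$. By~\eqref{Nlip} and~\eqref{models}, the mean square of $\psi_{j+1}-g\Nc(\Psi,Z)$ on the same ball is at most $C\eps_j^2$. Changing gauge by~\eqref{gauge2}, we obtain
\[
O_{j+1}\leq qO_j+C(\eps_j+\eps_{j+1}),\qquad q=C_1/K.
\]

Step 3: summation. We require that
\begin{equation}\label{K1}
K^2(2q)^4=16C_1^4K^{-2}\leq1/2.
\end{equation}
By iteration, $O_j\leq q^j+C\sum_{i\leq j}q^{j-i}\eps_i$. By H\"older's inequality and $\eps_i\leq1$,
\[
O_j^4\leq Cq^{4j}+C\sum_{i\leq j}(2q)^{4(j-i)}\eps_i^2.
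\]
Since $r_j^{-2}=K^{2(j-i)}r_i^{-2}$, it follows from~\eqref{K1} and~\eqref{eps} that $\sum_jr_j^{-2}O_j^4\leq C(1+W_A(x))$. Finally, $t_j\leq1-|\Psi|^2+2|S_j\psi_j-g\Psi|$. Hence $P_j(t_j^2)(x)\leq C(O_j^4+\eps_j^2)$ by~\eqref{models} and~\eqref{smooth}.
\end{proof}

\begin{lemma}\label{lem:errors}
Let $v\in C_c^\infty$, $f=|v|$ and $u_j=f\psi_j$. Define $e_j\geq0$ by
\[
r_j^2e_j^2=\|f-P_jf\|^2+\|\eps_jf\|^2+\|u_{j+1}-S_ju_j\|^2.
\]
Then $\sum_je_j^2\leq CQ_{0,1+W_A}(v)$.
\end{lemma}

\begin{proof}
The first term is handled by Lemma~\ref{lem:linear} and~\eqref{square}, and the second by~\eqref{eps}. For the third, let $\gamma=\gamma_{r_j}(y,\omega)$ where $y$ has density $\phi_j$. Then
\[
fS_j\psi_j-S_ju_j=(f-P_jf)S_j\psi_j+\E\big[(f-R_yf)(\tau_\gamma\psi_j-S_j\psi_j)\big],
\]
and $\E|\tau_\gamma\psi_j-S_j\psi_j|^2=t_j$. Put $a=|f-R_yf|$ and $m=\max(f,R_yf)$. Since $t_ja^2\leq m^2t_j^2+a^4/m^2$, with $0/0=0$, Lemma~\ref{lem:sections} gives
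\[
|u_{j+1}-S_ju_j|^2\leq C\Big(|f-P_jf|^2+\big(f^2+P_j(f^2)\big)t_j^2+\E[a^4/m^2]\Big).
\]
By~\eqref{transfer} and the symmetry of $P_j$, the integral of the middle term is at most
\[
C\|f-P_jf\|^2+C\int_G P_j(t_j^2)f^2\,\dd\rho.
\]
For the last term, let $J$ be the integral of $g=|\nabla v|$ along $x\gamma$. Then $a\leq\min(m,J)$ at $x$, so that $a^4/m^2\leq m^2\min(1,J/m)^3$. We apply Lemma~\ref{lem:cubic}, starting from the endpoint of $x\gamma$ where $f$ is larger, and find
\[
\int_G\E[a^4/m^2]\,\dd\rho\leq Cr_j^2\int_G\Gamma_{r_j}\,\dd\rho.
\]
It remains to sum over $j$, using Lemma~\ref{lem:sections} and~\eqref{Gammasum}.
\end{proof}

\subsection{Passage to the limit}

\begin{theorem}\label{teo:reverse}
There is $C>0$ with the following property. For every $A\in L^2_\loc(G;\Hc)$ there is a sequence of functions $\chi_m$, with $\nabla\chi_m\in L^2_\loc$ and $\sum_m|\chi_m|^2=1$ almost everywhere, such that
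\[
\sum_mQ_{A,1}(v\chi_m)\leq CQ_{0,1+W_A}(v),\qquad v\in\Dc.
\]
\end{theorem}

\begin{proof}
We keep the notation of Lemma~\ref{lem:errors}.

Step 1: transport depends essentially on the endpoint only. Let $\gamma$ and $\gamma'$ be random polygons with the same endpoint, such that $\bar\gamma\gamma'$ is admissible at scale $r_j$. The operator $\tau_{\bar\gamma\gamma'}$ is the multiplication by $e^{iI_{\bar\gamma\gamma'}A}$. By~\eqref{gauge1}, the function $h=\E|1-e^{iI_{\bar\gamma\gamma'}A}|^2$ satisfies $P_jh\leq C\eps_j^2$. Hence, by unitarity and~\eqref{transfer},
\begin{equation}\label{holonomy}
\E\|\tau_\gamma u_j-\tau_{\gamma'}u_j\|^2=\int_Ghf^2\,\dd\rho\leq Cr_j^2e_j^2.
\end{equation}

Now let $\gamma$ be a random polygon with endpoint $z\in B_{2r_{j+1}}$, of one of the following three kinds. It is empty, or a segment uniformly distributed in $\{|\xi|\leq r_{j+1}\}$, or a polygon of the path system at scale $r_{j+1}$ whose endpoint is uniform or has density $\phi_{j+1}$. Let $y$ have density $\phi_j$, and let $\gamma,y,\omega$ be independent. Then $zy\in B_{2r_j}$ has density at most $C/\mu(B_{r_j})$. So~\eqref{holonomy} applies to the polygons $\gamma\,\gamma_{r_j}(y,\omega)$ and $\gamma_{r_j}(zy,\omega)$. Averaging over $(y,\omega)$, and using $\|u_{j+1}-S_ju_j\|\leq r_je_j$, we get
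\begin{equation}\label{key}
\E\,\big\|\tau_\gamma u_{j+1}-\tau_j[\phi_j(z^{-1}\,\cdot\,)]u_j\big\|^2\leq Cr_j^2e_j^2.
\end{equation}

Step 2: second order estimates. Define
\[
b_j=r_j^{-1}\sup_{\varphi\in\Fc_j}\|\tau_j[\varphi]u_j\|,
\]
so that $b_0\leq C\|f\|$. Let $\varphi\in\Fc_{j+1}$. By~\eqref{key} with $z$ uniform, $\tau_{j+1}[\varphi]u_{j+1}$ is within distance $Cr_je_j$ of $\tau_j[(\varphi\mu)*\phi_j]u_j$. By Lemma~\ref{lem:flat}, the latter has norm at most $C_0K^{-2}r_jb_j$. Since $K\geq2C_0$, we conclude that
\[
b_{j+1}\leq\tfrac12b_j+Ce_j.
\]
By Lemma~\ref{lem:errors}, the numbers $a_j=b_j+e_j$ therefore satisfy
\begin{equation}\label{ell2}
\sum_ja_j^2\leq CQ_{0,1+W_A}(v).
\end{equation}
Lemma~\ref{lem:flat} applies also to the measures $\delta_e-\phi_{j+1}\mu$ and $\delta_{\exp\xi}-2\delta_e+\delta_{\exp(-\xi)}$ with $|\xi|\leq r_{j+1}$. Writing $\Delta_\xi^2=\tau_\xi-2+\tau_{-\xi}$, we deduce from~\eqref{key} in the same way that
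\begin{equation}\label{second}
\|u_{j+1}-S_{j+1}u_{j+1}\|^2+\fint_{|\xi|\leq r_{j+1}}\|\Delta^2_\xi u_{j+1}\|^2\,\dd\xi\leq Cr_j^2a_j^2.
\end{equation}

Step 3: conclusion. By~\eqref{second} and the definition of $e_j$,
\[
\|u_{j+1}-u_j\|\leq Cr_j(a_{j-1}+a_j),\qquad j\geq1.
\]
Hence $u_j$ converges in $L^2$. As $v$ is arbitrary and $\psi_j$ does not depend on it, $\psi_j$ converges in $L^2_\loc$ to a function $\psi$ with $|\psi|=1$. For $u=f\psi$ we have
\[
r_j^{-1}\|u-u_j\|\leq C\sum_{i\geq j-1}K^{j-i}a_i.
\]
Since $\|\Delta_\xi^2\|\leq4$, it follows from~\eqref{second}, \eqref{ell2} and Young's inequality for sequences that
\[
\sum_{j\geq1}r_j^{-2}\fint_{|\xi|\leq r_j}\|\Delta_\xi^2u\|^2\,\dd\xi\leq CQ_{0,1+W_A}(v).
\]
Adding the trivial bound for $|\xi|\geq r_1$, we obtain
\[
\int_\Hc\|\Delta_\xi^2u\|^2\,\frac{\dd\xi}{|\xi|^{\nu+2}}\leq CQ_{0,1+W_A}(v).
\]
Pass to polar coordinates and apply the spectral theorem to each unitary group $\tau_{t\xi}$. Since $\int_0^\infty(2-2\cos ts)^2t^{-3}\,\dd t=cs^2$, the last integral equals a positive constant times $\|\nabla_Au\|^2$; in particular $\nabla_Au\in L^2$.

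Thus $\nabla_A\psi\in L^2_\loc$, and by the Leibniz rule
\[
\|v\nabla_A\psi\|^2\leq2\|\nabla_Au\|^2+2\|\nabla f\|^2\leq CQ_{0,1+W_A}(v).
\]
This bound extends to $v\in\Dc$ by density. The theorem follows from the Leibniz rule again, if we take for $\chi_m$ the coordinates of $\psi$ in an orthonormal basis of $\hf$.
\end{proof}

\begin{corollary}\label{cor:weights}
Let $U\in L^1_\loc$ be real, and consider the inequalities
\[
\int_GU|u|^2\,\dd\mu\leq c_1Q_{A,1}(u),\qquad\int_GU|u|^2\,\dd\mu\leq c_2Q_{0,1+W_A}(u)
\]
for all $u\in\Dc$. The first implies the second with $c_2=Cc_1$, and the second implies the first with $c_1=Cc_2$.
\end{corollary}

\begin{proof}
Apply the first inequality to $u\chi_m$, sum over $m$, and use Theorem~\ref{teo:reverse}. Conversely, apply the second to $|u|$, and use Theorem~\ref{teo:Hardy} and the diamagnetic inequality.
\end{proof}

In particular, different path systems give comparable forms $Q_{0,1+W_A}$.

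\section{Eigenvalues and discreteness of the spectrum}\label{Sec:spectrum}

The two preceding theorems do not provide linear maps between the form domains. To compare eigenvalues, we first show that the min-max values are detected by disjointly supported functions.

\begin{lemma}\label{lem:disjoint}
If $\lambda_k(A,V)<\lambda$, then there are non-zero $v_1,\dots,v_k\in\Dc$, with disjoint supports, such that $Q_{A,V}(v_i)\leq C\lambda\|v_i\|^2$ for all $i$.
\end{lemma}

\begin{proof}
Since we work with $\rho$, we enlarge $\lambda$ by a constant factor and take orthonormal $u_1,\dots,u_k\in C_c^\infty$ with $Q_{A,V}(u_l)\leq\lambda$. Let $r=c\lambda^{-1/2}$. If $c$ is small, then $r$ is small because $\lambda>1$, and $\|u_l-S_ru_l\|\leq1/8$ by~\eqref{lip}. The operator $S_r$ has an integral kernel dominated by that of $P_r$. By Bessel's inequality,
\begin{equation}\label{Bessel}
\sum_l|S_ru_l(x)|^2\leq C/\rho(B(x,r)).
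\end{equation}

Let $t\in(0,1/4)$. From a maximal $tr$-separated set we obtain Lipschitz functions $\beta_\alpha$, supported in balls of radius $2tr$, such that
\[
\sum_\alpha\beta_\alpha^2=1,\qquad\sum_\alpha|\nabla\beta_\alpha|^2\leq C(tr)^{-2}.
\]
Each support meets at most $C$ others, with $C$ independent of $t$. Put
\[
m_\alpha=\sum_l\|\beta_\alpha u_l\|^2,\quad n_\alpha=\sum_l\|\beta_\alpha(u_l-S_ru_l)\|^2,\quad q_\alpha=\sum_lQ_{A,V}(\beta_\alpha u_l).
\]
Then $\sum m_\alpha=k$, $\sum n_\alpha\leq k/64$ and $\sum q_\alpha\leq C_t\lambda k$. Call $\alpha$ good if
\[
16n_\alpha+q_\alpha/(4C_t\lambda)<m_\alpha.
\]
The sum of $m_\alpha$ over the good indices is at least $k/2$. By~\eqref{Bessel} we have $m_\alpha\leq2n_\alpha+Ct^{d_0}$, so that $m_\alpha\leq Ct^{d_0}$ when $\alpha$ is good. Hence there are at least $ckt^{-d_0}$ good indices. If $t$ is a sufficiently small constant, $k$ of them correspond to disjoint supports. For each of these, some $l$ satisfies $Q_{A,V}(\beta_\alpha u_l)<4C_t\lambda\|\beta_\alpha u_l\|^2$.
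\end{proof}

\begin{theorem}\label{teo:main}
There is $C>0$, depending only on $G$, its sub-Riemannian structure and the path system, such that
\[
C^{-1}\lambda_k(0,V+W_A)\leq\lambda_k(A,V)\leq C\lambda_k(0,V+W_A)
\]
for all $A\in L^2_\loc(G;\Hc)$, all $V\in L^1_\loc$ with $V\geq1$, and all $k\geq1$. The same inequalities hold for the infima of the essential spectra.
\end{theorem}

\begin{proof}
Let $\lambda>\lambda_k(A,V)$ and take $v_i$ as in Lemma~\ref{lem:disjoint}. By Theorem~\ref{teo:Hardy} and the diamagnetic inequality, $Q_{0,V+W_A}(|v_i|)\leq C\lambda\|v_i\|^2$. The supports being disjoint, this bound holds on the span of the $|v_i|$. This proves the first inequality.

Now let $\lambda>\lambda_k(0,V+W_A)$, and apply Lemma~\ref{lem:disjoint} to the pair $(0,V+W_A)$. By Theorem~\ref{teo:reverse},
\[
\sum_mQ_{A,V}(v_i\chi_m)\leq C\lambda\|v_i\|^2=C\lambda\sum_m\|v_i\chi_m\|^2.
\]
So, for each $i$, some non-zero $v_i\chi_m\in\Dc$ has Rayleigh quotient at most $C\lambda$. These $k$ functions have disjoint supports, and the second inequality follows. For the last statement, let $k\to\infty$.
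\end{proof}

\begin{corollary}\label{cor:discrete}
Let $G$ be noncompact and $r>0$. The following are equivalent:
\begin{enumerate}
\item $H_{A,V}$ has purely discrete spectrum;
\item $\Ls+V+W_A$ has purely discrete spectrum;
\item the bottom of the Dirichlet (equivalently, Neumann) spectrum of $\Ls+V+W_A$ on $B(x,r)$ tends to $\infty$ as $x\to\infty$.
\end{enumerate}
They hold if $\mu(\{V+W_A\leq t\}\cap B(x,r))\to0$ as $x\to\infty$, for every $t>0$. They imply that $\int_{B(x,r)}(V+W_A)\,\dd\mu\to\infty$, and the converse is true if $V+W_A$ is a local Muckenhoupt $A_p$ weight for some $p<\infty$.
\end{corollary}

\begin{proof}
Theorem~\ref{teo:main} shows that (1) and (2) are equivalent. The other statements are \cite[Theorem 4.5, Proposition 4.6, Corollary 4.2 and Theorem 6.6]{BC}, applied to the locally integrable potential $V+W_A$.
\end{proof}

\subsection{Examples and remarks. The Euclidean spaces}

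On $\R^n$, dilations allow us to drop the normalization $V\geq1$. In~\eqref{Weucl}, the flux $\Phi(x,y,z)$ is understood as the circulation of $A$ along the boundary of the triangle. We denote by $\operatorname{cap}$ the Wiener capacity; when $n=2$, it is taken relative to the open square concentric with the given one and of twice its side.

\begin{theorem}\label{teo:eucl}
Let $n\geq2$, $A\in L^2_\loc(\R^n;\R^n)$ and $0\leq V\in L^1_\loc(\R^n)$.
\begin{enumerate}
\item For all $k\geq1$, we have $C_n^{-1}\lambda_k(0,V+\Wc_A)\leq\lambda_k(A,V)\leq C_n\lambda_k(0,V+\Wc_A)$.
\item Fix $c\in(0,1)$. Then $H_{A,V}$ has purely discrete spectrum if and only if, for every $s>0$,
\[
\inf_F\int_{Q\setminus F}(V+\Wc_A)\,\dd x\to\infty
\]
as the closed cube $Q$ of side $s$ goes to infinity. The infimum is over the compact sets $F\subseteq Q$ with $\operatorname{cap}F\leq c\operatorname{cap}Q$.
\item A real $U\in L^1_\loc$ satisfies $\int U|u|^2\leq c_1\int|\nabla_Au|^2$ on $\Dc$ for some $c_1>0$ if and only if it satisfies $\int U|u|^2\leq c_2\int(|\nabla u|^2+\Wc_A|u|^2)$ on $\Dc$ for some $c_2>0$.
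\end{enumerate}
\end{theorem}

\begin{proof}
Use the path system of segments, with $R=1$, and put $W^{(t)}=\int_0^tw_rr^{-3}\,\dd r$ for $t\in(0,\infty]$. By Fubini's theorem,
\[
W^{(\infty)}(x)=c_n\iint\frac{\sin^2\big(\frac12\Phi(x,x+y,x+y+\xi)\big)}{\max(|y|,|\xi|)^{2n+2}}\,\dd y\,\dd\xi\asymp\Wc_A(x),
\]
and $0\leq W^{(\infty)}-W^{(t)}\leq2t^{-2}$. The effective potential of $tA(t\,\cdot)$ is $t^2W^{(t)}(t\,\cdot)$. Theorem~\ref{teo:main}, applied to $tA(t\,\cdot)$ and $1+t^2V(t\,\cdot)$, gives
\[
\lambda_k(A,V)+t^{-2}\asymp\lambda_k(0,V+W^{(\infty)})+t^{-2}.
\]
Letting $t\to\infty$, we get (1). The same rescaling of Corollary~\ref{cor:weights} gives (3). Finally, the Mol\v{c}anov--Maz'ya--Shubin theorem~\cite{MS} states that the condition in (2) is necessary and sufficient for the discreteness of the spectrum of $H_{0,V+\Wc_A}$. So (2) follows from (1).
\end{proof}

We close with two cases in which $\Wc_A$ reduces to a familiar quantity.

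Suppose that the field $\dd A$ is a non-zero polynomial, and put
\[
m(x)=\sum_\alpha|\partial^\alpha\dd A(x)|^{1/(|\alpha|+2)}.
\]
Then $\Wc_A\asymp m^2$, with constants depending only on $n$ and on the degree. Indeed, both sides transform in the same way under translations and dilations. On the compact set of fields of bounded degree with $m(0)=1$, the quantity $\Wc_A(0)$ is continuous by dominated convergence. It is also positive, because $\Phi(0,\cdot,\cdot)\equiv0$ forces the radial gauge of $A$ to vanish. We thus recover the weight which governs polynomial fields in~\cite{MN,Shen1}.

Suppose next that $n=2$, and that $\dd A$ is continuous and compactly supported, with total flux $2\pi\alpha$. By rescaling and dominated convergence,
\[
\lim_{x\to\infty}|x|^2\,\Wc_A(x)=c\sin^2(\pi\alpha)
\]
for an absolute constant $c>0$. This is, up to constants, the Aharonov--Bohm weight of~\cite{LW}. The single formula~\eqref{Weucl} therefore covers both the regime where the size of the field matters and the one where only its flux modulo $2\pi$ does.

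\end{document}
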